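\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{Zeros and poles of unit root $L$-functions in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe how all the zeros and poles of a rank one unit root $L$-function vary under additive twists. Those of a given slope are Frobenius eigenvalues of $p$-adic Galois representations on the parameter space. For all but countably many $p$-adic weights, the joint monodromy of these representations is a full product of general linear groups, so that the zeros and poles of a general twist are simple and independent. We also count them. A general twist of large degree has asymptotically $cs^d$ zeros and $cs^d$ poles of slope at most $s$. The constant $c$ is explicit, and $d$ is the dimension of a flag variety of the monodromy group. The rank of the underlying isocrystal and the dimension of the base are arbitrary.
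\end{abstract}

\section{Introduction}

The unit roots in an algebraic family of $L$-functions over a finite field can be assembled into an Euler product. Dwork \cite{Dw} predicted that this product is $p$-adic meromorphic, and Wan \cite{W1,W2,W3} proved it. One then wants to know how many zeros and poles there are, whether they satisfy relations, and how they move in families. For a rank one unit root in a crystal of rank $r$ on $\mathbb A^n$, Wan's estimates \cite{W3} allow $O(s^{n+r-1})$ zeros and poles of slope at most $s$. These estimates come from an alternating product of entire functions, and they do not control the cancellation among its factors. Haessig and Sperber \cite{HS} began the study of families of unit root $L$-functions. Their paper, like that of Yang and Zhang \cite{YZ}, concerns the single zero of slope $0$. Here we treat every slope, for families obtained by additive twisting.

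We begin with the example of \cite{W1}. Throughout, $p$ is odd and $\Theta$ is Dwork's additive character of $\F_q$. For a closed point $y$ of $\mathbb G_m$, the exponential sums of $u_1+\cdots+u_N+y/(u_1\cdots u_N)$ have an $L$-function with reciprocal roots of slopes $0,1,\ldots,N$ \cite{Sp}. Let $\pi_0(y)$ be the unit root. To a weight $\kappa\in\Z_p$ and a Laurent polynomial $g$ we attach
\begin{equation}\label{E: def}
L(\kappa,g,T):=\prod_y\frac{1}{1-\pi_0(y)^\kappa\,\Theta(\Tr g(y))\,T^{\deg y}}.
\end{equation}
For general $\kappa$, and general $g$ in a suitable linear system, we will see that the zeros and poles of slope at most $s$ are simple, and that there are about a constant times $s^N$ of each.

For the general case, let $X$ be a smooth, affine, geometrically connected variety of dimension $n\ge1$ over $\F_q$. Let $M$ be an overconvergent $F$-isocrystal on $X$ with coefficients in a finite extension $K$ of $\Q_q$. We assume:
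\begin{enumerate}
\item[(H1)] There is a finite \'etale map $(x_1,\ldots,x_n):X\to\mathbb A^n$, say of degree $\delta$.
\item[(H2)] The Frobenius eigenvalues of $M$ are Weil numbers of a fixed weight, and the arithmetic monodromy group $G$ of $M$ is connected and reductive.
\item[(H3)] The slopes of $M$ are non-negative and are the same at all points. At each closed point $y$ there is exactly one unit root $\pi_0(y)$, and it is a $1$-unit.
\end{enumerate}
Any geometric family with a single generic unit root can be put in this form: keep the irreducible constituent containing the unit root, shrink $X$ (see \cite{K1} for (H1)), and pass to a finite \'etale cover.

The stabilizer $P\subset G$ of the slope zero line in a fiber of $M$ is a parabolic subgroup. Set $d:=\dim G/P$. We assume $d\geq1$, since otherwise the unit root part is overconvergent. Let $\lambda_1,\ldots,\lambda_d>0$ be the slopes on $\operatorname{Lie}G/\operatorname{Lie}P$, and let $b$ be the total dimension of the cohomology of the nilradical of $\operatorname{Lie}P$.

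Fix a finite dimensional $\F_q$-space of functions which contains $1$ and generates the coordinate ring of $X$. Let $\W_0$ be the span of the products of two of its elements, and let $\W$ be any finite dimensional space of functions containing $\W_0$. We regard $\W$ as an affine space over $\F_q$. For $g\in\W(\F_{q^f})$, define $L(\kappa,g,T)$ by (\ref{E: def}), the product running over the closed points of $X\otimes\F_{q^f}$, and set $L^*:=L^{(-1)^{n+1}}$. We normalize $\ord q=1$ and fix compatible rational powers $q^\lambda$. The slope of a reciprocal zero or pole $\beta$ is $(\ord\beta)/f$.

\begin{theorem}\label{T: variation}
Let $\kappa\in\Z_p$. There are unique virtual continuous $\overline\Q_p$-representations $E_\lambda(\kappa)$, $\lambda\in\Q$, of the absolute Galois group of $\F_q(\W)$ with the following property. For every $s$, only finitely many $E_\lambda(\kappa)$ with $\lambda\le s$ are nonzero, and there is a dense open $U\subset\W$ on which they are unramified and such that, for all $f$, all $g\in U(\F_{q^f})$ and all $\lambda\le s$, the slope $\lambda$ part of $L^*(\kappa,g,T)$ is
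\[
\det\big(1-q^{f\lambda}T\Frob_g\mid E_\lambda(\kappa)\big).
\]
\end{theorem}

Write each $E_\lambda(\kappa)$ as a difference of semisimple representations without a common constituent. Let $N^+(\kappa,s)$ and $N^-(\kappa,s)$ be the total dimensions, over $\lambda\le s$, of the positive and of the negative parts. The next two theorems are our main results.

\begin{theorem}\label{T: monodromy}
There is a countable set $\Sigma\subset\Z_p$ such that the following hold for every $\kappa\notin\Sigma$.
\begin{enumerate}
\item Every irreducible constituent of every $E_\lambda(\kappa)$ has multiplicity $\pm1$.
\item For every $s$, the image of the geometric Galois group is Zariski dense in $\prod_{\lambda\le s}\prod_{E}\GL(E)$, where $E$ runs over the irreducible constituents of $E_\lambda(\kappa)$.
\item $N^\pm(\kappa,s)\gg s^d$ as $s\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T: count}
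Let $\W$ be the sum of $\W_0$ and the space of polynomials of degree at most $e$ in $x_1,\ldots,x_n$, where $p\nmid e(e-1)$ and $e$ is sufficiently large in terms of the data above. Then, uniformly for $\kappa\notin\Sigma$ and $s\ge1$,
\begin{equation}\label{E: Weyl}
N^\pm(\kappa,s)=\frac{\delta\,(e-1)^n\,b}{2\,d!\,\lambda_1\cdots\lambda_d}\;s^d+O(s^{d-1/2}).
\end{equation}
For $\kappa\in\Sigma$ the right side is an upper bound.
\end{theorem}

\begin{corollary}\label{C: fibers}
Let $\W$ be arbitrary, and fix $\kappa\notin\Sigma$, $s$, and $J\ge1$. As $f\to\infty$, the following hold for a proportion tending to $1$ of the $g\in\W(\F_{q^f})$. The function $L^*(\kappa,g,T)$ has exactly $N^+(\kappa,s)$ zeros and $N^-(\kappa,s)$ poles of slope at most $s$, all of them simple. If $\beta_j$ are their reciprocals, then the units $\beta_j/q^{\ord\beta_j}$ satisfy no nontrivial multiplicative relation with exponents of absolute value at most $J$.
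\end{corollary}

\medskip\noindent{\bf Remark.} The Kloosterman example satisfies the hypotheses as it stands, with $x_1=y^p+y^{-1}$. Its geometric monodromy group is $\SL_{N+1}$ for even $N$ and $\operatorname{Sp}_{N+1}$ for odd $N$ \cite{Ka2}. In both cases $d=N$ and $\lambda_i=i$. The nilradical is abelian in the first case, so that $b=2^N$. It is a Heisenberg algebra in the second, so that $b=2\binom{N}{(N-1)/2}$.

\medskip\noindent{\bf Remark.} Some exceptional weights are necessary, since $L(0,g,T)$ is rational. We will see that there is a constant $C$ such that the assertions about slopes at most $s$ hold at every integer $\kappa\ge C(s+1)$. We do not prove that any given integer, such as $\kappa=1$, lies outside $\Sigma$. Also, the set of good twists in Corollary \ref{C: fibers} depends on $s$, and no asymptotic formula is claimed for a single twist.

\medskip\noindent{\bf Remark.} On $\mathbb G_m^n$, the Fredholm determinant which Dwork's trace formula attaches to the unit root crystal itself is $\prod_{i\ge0}L^*(q^{fi}T)^{\binom{n+i-1}{i}}$. Wan suggested in \cite[\S1]{W1} that such determinants need not be entire. Corollary \ref{C: fibers} shows that poles are the rule: for a general twist, a pole of $L^*$ of slope at most $s$ cannot cancel in this product.

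\medskip
The proof of Theorem \ref{T: variation} combines the infinite symmetric powers of \cite{W3,Ha,HS} with a version, in infinite rank, of Katz's slope filtration \cite{Ka1}. For the other theorems we work first at a large integral weight. There we replace Wan's alternating product by a shorter one, indexed by Kostant's Weyl group elements. We show that nothing further cancels by using the moment method of Larsen and Katz \cite{Ka3} and D'Addezio's parabolicity theorem \cite{DA2}. The slopes of the factors are bounded in one direction by stationary phase, and in the other by a Dwork estimate which is uniform over all representations of $G$. Analyticity in $\kappa$ then carries these facts to general weights.

\section{Twisted family}\label{S: family}

We enlarge $K$ whenever convenient. Let $\cO$ be its ring of integers, $\varpi$ a uniformizer, and $\pi\in K$ a solution of $\pi^{p-1}=-p$. All Frobenius lifts are $q$-power lifts and are $K$-linear.

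\bigskip\noindent{\bf Overconvergent functions.} Let $B^\dagger$ be the finite \'etale algebra over $\cO[x_1,\ldots,x_n]^\dagger$ which lifts $X$, and let $\hat B$ be its completion. It is a free module, by the Quillen--Suslin theorem. For $r>1$ close to $1$ it defines a finite \'etale cover $X_r$ of the closed polydisc of radius $r$. The map $x_i\mapsto x_i^q$ extends uniquely to a lift $\sigma$ of Frobenius, which maps $X_{r^{1/q}}$ to $X_r$. Let $\psi$ be the trace along this map, acting on differential forms. It commutes with $d$, and $\psi(v\cdot\sigma^*v')=\psi(v)\cdot v'$.

\bigskip\noindent{\bf Frobenius.} Lift a basis of $\W$ to elements $\hat g_j\in B^\dagger$, and set
\[
\hat g_t:=\sum_jt_j\hat g_j,\qquad \theta_t:=\exp\pi\big(\hat g_t-\sigma(\hat g_{t^q})\big),
\]
where $\sigma$ acts on $B^\dagger$ only. The series $\exp\pi(z-z^q)$ converges, with values of absolute value $1$, for $|z|<p^{(p-1)/pq}$. Since $\hat g_j^q\equiv\sigma\hat g_j \pmod p$ for lifts defined over $\Z_q$, which we choose, $\theta_t$ is analytic on $\{|t_j|\le1\}\times X_{r^{1/q}}$ when $r$ is close to $1$.

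For a square matrix $\Phi$ of functions on $X_r$, define an operator on row vectors of $l$-forms on $X_r$ by
\[
\alpha_t(v):=\psi(v\,\theta_t\,\Phi).
\]
It is completely continuous. Let $t$ be the Teichm\"uller lift of the coordinates of $g\in\W(\F_{q^f})$. By the trace formula of Dwork and Monsky \cite{Mo,W2}, the $L$-function of the $\sigma$-module $\Phi$, twisted by $\Theta(g)$, is
\begin{equation}\label{E: trace}
\prod_{l=0}^n\det\big(1-T\,\alpha_{t^{q^{f-1}}}\cdots\alpha_{t^q}\alpha_t\mid l\text{-forms}\big)^{(-1)^{l+1}}.
\end{equation}
All of this applies equally to a finite \'etale cover of $X$.

\bigskip\noindent{\bf Slopes and roots.} Each representation $V$ of $G$ gives an overconvergent $F$-isocrystal with constant slopes, which we also call $V$. Over $\hat B[1/p]$ it has a slope filtration, with the smaller slopes as subobjects. After dividing Frobenius by $q^\lambda$, the graded piece $\gr_\lambda V$ corresponds to a $p$-adic representation of $\pi_1(X)$; see \cite{Ka1,K4}. These constructions are exact and respect tensor products. After enlarging $K$, they therefore give an element $\Delta$ of a split maximal torus of $G$, acting by $q^\lambda$ on $\gr_\lambda V$, and a continuous homomorphism
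\[
\xi:\pi_1(X)\longrightarrow Z_G(\Delta)(K).
\]
The Frobenius eigenvalues on $V$ at $y$ are those of $\Delta^{\deg y}\xi(\Frob_y)$. For a weight $\mu$ of the torus put $\slope(\mu):=\ord\mu(\Delta)$.

Choose the positive roots so that they have slope at most $0$. Let $\omega$ be the unique weight of $M$ of slope $0$. Adding a positive root to $\omega$ cannot give a weight of $M$. Hence $\omega$ is a highest weight, and $P$ is parabolic. Let $a_1,\ldots,a_d$ be the positive roots with $\langle\omega,a_i^\vee\rangle>0$. Each $\omega-a_i$ is a weight of $M$, so $\lambda_i=-\slope(a_i)$ is positive.

\begin{lemma}\label{L: bases}
\begin{enumerate}
\item After adding to $M$ a projective module with zero Frobenius, there is a basis over $B^\dagger[1/p]$ whose Frobenius matrix is integral and congruent to $\operatorname{diag}(1,0,\ldots,0)$ modulo $\varpi$.
\item There are a finite \'etale cover $Y\to X$ and an overconvergent trivialization on $Y$ of the $G$-torsor of $M$ in which Frobenius is $A\Delta$ and the connection is $d+\Gamma$, where $A$ takes values in $G$, $\Gamma$ takes values in $\operatorname{Lie}G$, and
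\[
A\equiv1,\qquad\Gamma\equiv0,\qquad\Delta\Gamma\Delta^{-1}\equiv0\pmod\varpi
\]
in a fixed basis of weight vectors of the defining representation.
\end{enumerate}
\end{lemma}

\begin{proof}
We work first over $\hat B[1/p]$. A filtered fiber functor on an affine scheme of characteristic zero splits \cite[IV.2]{Sa}, so we may identify $V$ with $\gr V$, compatibly with tensor products. Frobenius and the connection then differ from those of $\gr V$ by terms which strictly lower the slope. Conjugating by a suitable power of $\Delta$ makes these terms as small as we wish. It therefore suffices to treat $\gr M$.

For (1), take the projective lattices in the $\gr_\lambda M$ attached to $\xi$-stable lattices. Frobenius is zero modulo $\varpi$ when $\lambda>0$. By (H3), the lattice of slope $0$ has a generator fixed modulo $\varpi$. Add a complement to make the sum of the other lattices free. The complement descends to $B^\dagger$, because idempotents lift from the special fiber. Now approximate the basis by an overconvergent one.

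For (2), let $\mathcal Z$ be the formal group scheme obtained by exponentiating a small Lie lattice of $Z_G(\Delta)$, so that its special fiber is a vector group and its points are congruent to $1$ modulo $\varpi$. Choose $Y$ so that $\xi(\pi_1(Y))\subset\mathcal Z(\cO)$. The $\mathcal Z$-torsor attached to $\xi$ on the affine formal lift of $Y$ is trivial. In a trivialization, Frobenius is $A\Delta$ with $A\equiv1$. We have $dA+\Gamma A=A\,\sigma^*\Gamma$, and $\sigma^*$ is divisible by $p$ on $1$-forms, so $\Gamma\equiv0$. On $\gr M$ the matrix $\Gamma$ commutes with $\Delta$. Finally, the $G$-torsor is a smooth affine scheme, so its overconvergent sections are dense in its convergent sections \cite[\S2.4]{vdP}. The required congruences are open conditions.
\end{proof}

\section{Infinite symmetric powers}\label{S: sym}

Let $\Phi=(\Phi_{ij})_{0\le i,j\le h}$ be the matrix of Lemma \ref{L: bases}(1). For $r$ close to $1$ it differs from $\operatorname{diag}(1,0,\ldots,0)$ on $X_r$ by at most some $\epsilon<1$. Introduce variables $z_1,\ldots,z_h$, and put $z_0:=1$ and $\Phi_j:=\sum_i\Phi_{ij}z_i$. Following Wan, let $[\Phi]_\kappa$ be the matrix of
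\[
z_1^{j_1}\cdots z_h^{j_h}\longmapsto\Phi_0^{\kappa-|j|}\,\Phi_1^{j_1}\cdots\Phi_h^{j_h}.
\]
Its $j$-th column has norm at most $\epsilon^{|j|}$, and it is analytic in $\kappa$ on every sufficiently small disc about a point of $\Z_p$. If positive integers $k$ tend to infinity and tend $p$-adically to $\kappa$, then $\Sym^k\Phi$, extended by zero, tends to $[\Phi]_\kappa$ in norm.

Let $\alpha^{i,l}_t(\kappa)$ be the operator $\alpha_t$ on $l$-forms for the matrix $[\Phi]_{\kappa-i}\otimes\wedge^i\Phi$. It is completely continuous. Every square matrix $\phi$ satisfies
\[
\Tr\phi^k=\sum_i(-1)^{i-1}(i-1)\Tr(\Sym^{k-i}\phi\otimes\wedge^i\phi).
\]
Apply (\ref{E: trace}) to each term and let $k$ tend to $\kappa$. We obtain the finite product
\begin{equation}\label{E: Wan}
L(\kappa,g,T)=\prod_{i,l}\det\big(1-T\,\alpha^{i,l}_{t^{q^{f-1}}}(\kappa)\cdots\alpha^{i,l}_t(\kappa)\big)^{(-1)^{i+l}(i-1)}.
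\end{equation}

\bigskip\noindent{\bf Slope decomposition.} For a perfect $\F_q$-algebra $R$, put $K_R:=K\otimes_{\Z_q}W(R)$, with its Frobenius automorphism $\sigma$. Let $\mathbb L$ be this ring when $R$ is the perfection of $\F_q(\W)$. It is a complete discretely valued field. We call an infinite matrix \emph{null} if its entries tend to $0$.

\begin{lemma}\label{L: DM}
Let $\alpha$ be a $\sigma$-linear operator on $V=c_0(\mathbb L)$ with null matrix. Then $V=V_1\oplus V_2$, where both summands are closed and stable, $V_1$ is finite dimensional with slopes at most $0$, and $\|\alpha^j|_{V_2}\|\to0$. The projection onto $V_1$ has a null matrix.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of series $\sum_{j\ge0}Z^jc_j$ with $c_j\to0$ in $\mathbb L$, where $cZ=Z\sigma(c)$. Weierstrass division holds on both sides. Thus $\mathcal R$ is a principal ideal domain, and its finitely generated torsion modules are finite dimensional over $\mathbb L$. Define an injective left $\mathcal R$-linear endomorphism of $c_0(\mathcal R)$ by
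\[
u\Big(\sum Z^jv_j\Big):=\sum Z^j(v_j-Z\alpha v_j).
\]
Since $\alpha$ is a finite matrix plus a matrix of norm less than $1$, the map $u$ is an isomorphism plus a map of finite rank. Its cokernel is therefore that of an injective endomorphism of a finite free $\mathcal R$-module, and so is finite dimensional. In particular $u$ has closed image. The kernel of $V\to\operatorname{coker}u$ is $V_2:=\{v:\alpha^jv\to0\}$, which is thus closed and of finite codimension.

The Banach--Steinhaus theorem and complete continuity give $\|\alpha^j|_{V_2}\|\to0$. It follows that an orbit which tends to $0$ modulo $V_2$ tends to $0$. Hence $\alpha$ is bijective on $V/V_2$, with slopes at most $0$, and its negative powers are bounded there. If $\iota$ is a linear section of $V\to V/V_2$, then $\alpha^j\iota\alpha^{-j}$ converges to an equivariant section. Let $V_1$ be its image. The projection $\operatorname{pr}$ onto $V_1$ equals $(\alpha|_{V_1})^{-1}\circ\operatorname{pr}\circ\,\alpha$. It has finite rank and its columns tend to $0$, so its matrix is null.
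\end{proof}

\begin{proposition}\label{P: families}
Fix $s\in\Q$ and $\kappa_0\in\Z_p$. There are a closed disc $\Omega$ about $\kappa_0$, with Tate algebra $\cO_\Omega$, a dense open $U\subset\W$, and continuous representations $E_\lambda^\pm$ of $\pi_1(U)$ on finite free $\cO_\Omega$-modules, for $\lambda\le s$ and almost all zero, such that the slope $\lambda$ part of $L^*(\kappa,g,T)$ is
\[
\frac{\det(1-q^{f\lambda}T\Frob_g\mid E^+_\lambda(\kappa))}{\det(1-q^{f\lambda}T\Frob_g\mid E^-_\lambda(\kappa))}
\]
for all $\kappa\in\Omega\cap\Z_p$ and $g\in U(\F_{q^f})$.
\end{proposition}

\begin{proof}
It suffices to treat one determinant in (\ref{E: Wan}). Let $\mathcal A(\kappa,t)$ be the matrix of the operator, acting on row vectors. After conjugation by a constant diagonal matrix whose entries tend slowly to $0$, it is null, and the determinant is unchanged. Send each $t_j$ to the Teichm\"uller lift of the $j$-th coordinate function of $\W$. The determinant is then the specialization at $g$ of that of the $f$-th iterate of the semilinear operator $\mathcal A\sigma$ on column vectors.

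Apply Lemma \ref{L: DM} to $\alpha=q^{-s}\mathcal A(\kappa_0)\sigma$. A null idempotent is close to a finite idempotent matrix, and hence conjugate to it. So a change of basis of the form $1+(\text{null})$ makes $V_1$ and $V_2$ coordinate subspaces. Decompose $V_1$ into isoclinic parts, and choose in the part of slope $\lambda$ a lattice on which $q^{-\lambda}\mathcal A(\kappa_0)\sigma$ is bijective. On $V_2$ use the lattice
\[
\{v:\|\alpha^jv\|\le|c|^j\text{ for all }j\ge0\},
\]
where $c\in K$ and $|c|<1$ is close to $1$. This lattice is open and contains almost all the basis vectors, so passing to it is a finite change of basis. In the resulting basis, $\mathcal A(\kappa_0)$ is block diagonal. It has finitely many finite blocks $q^\lambda u_\lambda$, with $\lambda\le s$ and $u_\lambda$ integral and integrally invertible, and one more block of norm less than $|q^s|$.

The rings $K_R$, with $R$ the perfected coordinate ring of a dense affine open $U\subset\W$, have dense union in $\mathbb L$. Approximate our change of basis by a finite one defined over such a ring. After shrinking $U$ and $\Omega$, the matrix $\mathcal A(\kappa)$ has the above block form over $K_R\widehat\otimes\cO_\Omega$, up to an error of norm less than $|q^s|$. We now split off the finite blocks in order of increasing slope. At each step the equation for a stable graph over the first block is solved by a contraction, since all the other blocks are smaller. The result is block triangular. Its diagonal blocks are $q^\lambda u'_\lambda(\kappa)$, with $u'_\lambda$ invertible and independent of $\kappa$ modulo $\varpi$, and a last block of norm less than $|q^s|$. The last block contributes only slopes greater than $s$.

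Finally, solve $u'_\lambda\,\sigma(S)=S$ for an invertible matrix $S$, modulo successive powers of $\varpi$. The first step is Lang's theorem. Each later step is a finite set of Artin--Schreier equations, one for each power of the coordinate on $\Omega$ which occurs. Each step thus takes place on a finite \'etale cover of $U$. The group $\pi_1(U)$ acts on $S$ through $\sigma$-invariant matrices, which have entries in $\cO_\Omega$. This is the required representation.
\end{proof}

Theorem \ref{T: variation} follows on setting $E_\lambda(\kappa):=[E^+_\lambda(\kappa)]-[E^-_\lambda(\kappa)]$. Uniqueness follows from Chebotarev's theorem.

\section{Integral weights}\label{S: integral}

Let $\rho$ be half the sum of the positive roots. Let $I$ be the set of Weyl group elements $w$ for which $\eta_w:=w\rho-\rho$ is dominant for the Levi factor of $P$. Each $\eta_w$ is a sum of distinct roots $-a_i$. Let $F_w$ be the irreducible representation of the Levi factor with highest weight $\eta_w$. Kostant's theorem \cite{Ko} gives
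\begin{equation}\label{E: Kostant}
\sum_{w\in I}(-1)^{\ell(w)}\ch F_w=\prod_{i=1}^d(1-e^{-a_i}),\qquad\sum_{w\in I}\dim F_w=b.
\end{equation}
As $d\ge1$, the elements of even length and those of odd length each contribute $b/2$ to the last sum. For a large integer $k$, the weight $k\omega+\eta_w$ is dominant. Let $V_w$ be the irreducible representation of $G$ with this highest weight. From now on, $C$ denotes constants which do not depend on $k$ or $s$.

\begin{lemma}\label{L: characters}
Let $\gamma$ be the least positive slope of $M$. Modulo weights of slope at least $\gamma k-C$,
\[
\ch V_w\equiv\frac{e^{k\omega}\ch F_w}{\prod_i(1-e^{-a_i})},\qquad\sum_{w\in I}(-1)^{\ell(w)}\ch V_w\equiv e^{k\omega}.
\]
The least slope of $V_w$ lies in $[0,C]$, and its greatest slope is at least $\gamma k-C$.
\end{lemma}

\begin{proof}
In Weyl's character formula for $V_w$, the Weyl group elements which fix $\omega$ contribute the displayed fraction. Any other element $v$ sends $\omega$ to a weight of $M$ of slope at least $\gamma$, and so contributes only weights of slope at least $\gamma k-C$. The weight $v(k\omega+\eta_w)$ of $V_w$ satisfies the same bound. The least slope is $\slope(\eta_w)$. The second congruence follows from the first and (\ref{E: Kostant}).
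\end{proof}

An Euler product whose local reciprocal roots and poles all have slope greater than $s$ has no zero or pole of slope at most $s$. Hence, when $k\ge C(s+1)$,
\begin{equation}\label{E: short}
L(k,g,T)\quad\text{and}\quad\prod_{w\in I}L(V_w\otimes\Theta(g),T)^{(-1)^{\ell(w)}}
\end{equation}
have the same zeros and poles of slope at most $s$.

\bigskip\noindent{\bf Fourier transform.} Fix a prime $\ell\ne p$ and an isomorphism $\overline\Q_\ell\cong\overline\Q_p$. We use the following results on a smooth variety over a finite field.
\begin{enumerate}
\item[(A)] An overconvergent $F$-isocrystal with algebraic Frobenius eigenvalues has an $\ell$-adic companion, that is, a lisse Weil sheaf with the same Frobenius polynomials \cite{AE,K2}. Conversely, a lisse sheaf with algebraic Frobenius eigenvalues has an overconvergent companion \cite[Theorem 0.1.2]{K3}.
\item[(B)] Semisimple companions have the same neutral components of their arithmetic and geometric monodromy groups, together with the defining representations \cite{DA1}.
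\item[(C)] If an overconvergent $F$-isocrystal has constant slopes, then the geometric monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent geometric monodromy group \cite[Theorem 1.1.1]{DA2}. For a unit root object, the convergent group is the Zariski closure of the image of the geometric fundamental group \cite[Proposition 3.7]{Cr}.
\end{enumerate}
Statement (C) extends to coefficients in $K$ by restriction of scalars.

Let $\cF$ be a lisse sheaf on $X$ with constant slopes, whose eigenvalues are Weil numbers of a fixed weight. Evaluation embeds $X$ as a closed subvariety of the dual of $\W$, so the Fourier transform of $\cF[n]$ is a pure perverse sheaf on $\W$ \cite{La}. Hence, for $g$ in a dense open $U$, the groups $H^i_c(X_{\overline\F_q},\cF\otimes\mathcal L_\Theta(g))$ vanish for $i\ne n$, and for $i=n$ they form a pure lisse sheaf $H(\cF)$. By (A) we may shrink $U$ so that its slopes are constant. For any object $V$ with constant slopes, put
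\[
h_V(s):=\sum_\lambda\max(s-\lambda,0),
\]
the sum running over its slopes with multiplicity. This is the maximum, over $j$, of $js$ minus the sum of the $j$ least slopes.

Let $m$ be an integer such that some member of $\W$ has at least $m$ nondegenerate critical points. Such points persist under deformation, so a general member has at least $m$ as well. We may always take $m=1$, by using a sum of squares of local coordinates. In Theorem \ref{T: count} we may take $m=\delta(e-1)^n$, by using $\sum(x_i^e-ex_i)$.

\begin{lemma}\label{L: phase}
We have $h_{H(\cF)}(s)\ge m\,h_\cF(s-n/2)$ for all $s$. The greatest slope of $H(\cF)$ is at least that of $\cF$.
\end{lemma}

\begin{proof}
We first recall an argument of Deligne \cite{De}. Suppose that all Frobenius slopes of a lisse sheaf $\mathcal G$ on a smooth curve are at least $\lambda$. Then the same holds for a lift of Frobenius at a boundary point. To see this, pass to a finite cover on which the inertia at that point is unipotent, and remove one further point. The Euler product, together with the description of $H^2_c$ by coinvariants, shows that $H^1_c$ has slopes at least $\lambda$. The inertia invariants inject into $H^1_c$. By the monodromy filtration, the other local eigenvalues are those on the invariants multiplied by non-negative powers of $q$.

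Now take $g\in U$, over some $\F_{q^f}$, with rational nondegenerate critical points $y_1,\ldots,y_m$. On a dense open part of the line $\tau\mapsto\tau g$, the sheaf $H(\cF)$ is a shift of the Fourier transform of $Rg_!\cF$. Compactify the map $g$. Each $y_i$ is an isolated point of the support of the vanishing cycles. So it contributes a direct summand to the vanishing cycles of $Rg_!\cF$ at $g(y_i)$, namely $\cF_{y_i}$ tensored with the rank one vanishing cycle of a quadratic singularity. By stationary phase \cite[\S\S2.3--2.5]{La}, the eigenvalues of a lift of Frobenius at $\tau=\infty$ include, for each $i$, those on $\cF_{y_i}$ multiplied by $q^{fn/2}$ and a root of unity. Thus the local slopes at $\infty$ include $m$ copies of the slopes of $\cF$, each increased by $n/2$. Apply the first paragraph to the exterior powers of $H(\cF)$ on this line, and to its dual.
\end{proof}

\bigskip\noindent{\bf Monodromy.} The geometric monodromy group of $M$ contains $[G,G]$, and the highest weights of the $V_w$ differ by nonzero elements of the root lattice. So the $V_w$ are geometrically irreducible and pairwise geometrically non-isomorphic. The same holds for their companions $\cF_w$. Put $H_w:=H(\cF_w)$. Let $\gr_\lambda H_w$ be the $p$-adic representation of $\pi_1(U)$ attached to the slope $\lambda$ piece of its semisimple overconvergent companion.

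\begin{proposition}\label{P: integral}
Let $k\ge C(s+1)$. Then $E_\lambda(k)=\sum_w(-1)^{\ell(w)}[\gr_\lambda H_w]$ for $\lambda\le s$, and the geometric fundamental group of $U$ has Zariski dense image in
\[
\prod_{\lambda\le s}\prod_{w\in I}\GL(\gr_\lambda H_w).
\]
\end{proposition}

\begin{proof}
The first assertion follows from (\ref{E: short}). For the second, Lemmas \ref{L: characters} and \ref{L: phase} show that each $H_w$ has at least two different slopes, one of which exceeds $s$.

Suppose that $g(y_1)+g(y_2)=g(y_3)+g(y_4)$ for all $g\in\W_0$. In the affine embedding of $X$ used to define $\W_0$, this says that $y_1+y_2=y_3+y_4$ and $(y_1-y_2)^{\otimes2}=(y_3-y_4)^{\otimes2}$. As $p$ is odd, $\{y_1,y_2\}=\{y_3,y_4\}$. (For the use of such Sidon sets to compute moments, compare \cite{FFK}.) Put $Q:=q^f$. Let $\phi_w$ and $S_w$ be the trace functions over $\F_Q$ of $\cF_w$ and $H_w$, normalized to weight $0$ and viewed in $\mathbb C$. Extending the sum from $U$ to $\W$ and using orthogonality of characters, we find
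\[
\frac{1}{\#\W(\F_Q)}\sum_{g\in U(\F_Q)}|S_w(g)S_{w'}(g)|^2\le Q^{-2n}\Big(\sum_y|\phi_w|^2\sum_y|\phi_{w'}|^2+\Big|\sum_y\phi_w\overline{\phi_{w'}}\Big|^2\Big).
\]
By Deligne's theorem on weights, the right side tends to $2$ if $w=w'$, and to $1$ otherwise. By the same theorem, the upper limit of the left side is the dimension of the space of geometric homomorphisms from $\End H_w$ to $\End H_{w'}$. Thus the trace zero parts $\mathfrak{sl}(H_w)$ are geometrically irreducible, nontrivial, and pairwise non-isomorphic.

The Lie algebra of the geometric monodromy group of $H_w$ is semisimple, and is a subrepresentation of $\mathfrak{sl}(H_w)$. If it were zero, the arithmetic monodromy would normalize a finite irreducible group. It would then be finite modulo scalars, and $H_w$ would have only one slope. So this Lie algebra is $\mathfrak{sl}(H_w)$. These algebras are simple factors of the Lie algebra belonging to $\bigoplus H_w$. They are distinct factors, being non-isomorphic representations. Hence the geometric monodromy group of $\bigoplus H_w$ contains $\prod\SL(H_w)$.

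By (B), this also holds for the overconvergent companions. By (C), the convergent monodromy group contains the stabilizer of the slope filtration in $\prod\SL(H_w)$. Since each $H_w$ has a slope greater than $s$, this stabilizer maps onto the displayed product. The last part of (C) completes the proof.
\end{proof}

\section{Newton polygons}\label{S: Newton}

In this section $\W$ is as in Theorem \ref{T: count}, and $m=\delta(e-1)^n$. We prove an estimate opposite to that of Lemma \ref{L: phase}. The method is that of Dwork and of Adolphson and Sperber \cite{AS}. What matters is that neither $e$ nor the constant depends on the representation.

\begin{proposition}\label{P: Hodge}
Let $Y\to X$ be the cover in Lemma \ref{L: bases}, say of degree $\delta'$. For sufficiently large $e$ there is a constant $C$ with the following property. Let $V$ be any irreducible representation of $G$, let $\cF$ be its companion, and let $\cF_Y$ be the direct image on $X$ of the pullback of $\cF$ to $Y$. Then $h_{H(\cF_Y)}(s)\le\delta'm\,h_V(s+C)$ for all $s$.
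\end{proposition}

\begin{proof}
Define $r$ by $r^e=p^{3/5}$, and note that $1/(p-1)<3/5<(p-1)/p$. Take as a basis of $\W$ the monomials of degree at most $e$, together with some members of a fixed basis of $\W_0$. Then $\theta_t$ converges on $Y_{r^{1/q}}$ for large $e$. Below, $o(1)$ refers to $e\to\infty$, that is, to $r\to1$.

Fix a basis of the lift of $Y$ over $\cO[x]^\dagger$. Give the functions on $Y_r$ the maximum of the Gauss norms, at radius $r$, of their $\delta\delta'$ coordinates. The basis and its dual basis for the trace form are integral and overconvergent. So this norm agrees with the supremum norm up to a factor $1+o(1)$, and $\partial_i:=\partial/\partial x_i$ has norm at most $1+o(1)$. For large $e$, the matrices $A^{\pm1}$, $\Gamma$ and $\Delta\Gamma\Delta^{-1}$ of Lemma \ref{L: bases} have supremum norm at most $1$ on $Y_r$.

Realize $V$ inside a tensor construction on the defining representation and its dual. In the induced norm, $V$ has an orthonormal basis of weight vectors. The matrices by which $A$, $\Gamma$ and $\Delta\Gamma\Delta^{-1}$ act on $V$ again have supremum norm at most $1$. We denote them by the same letters.

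Write $\Gamma=\sum\Gamma_i\,dx_i$. On row vectors of functions define the commuting operators
\[
D_{t,i}(v):=\partial_iv+\pi(\partial_i\hat g_t)\,v-v\,\Gamma_i.
\]
Their Koszul complex consists of the row vectors of differential forms. Horizontality of $\Phi=A\Delta$ shows that $\alpha_t$ is a chain map from the complex for $t$ to the complex for $t^q$.

Let $g$ be general, with Teichm\"uller coordinates $t$, and let $g_e$ be the part of $g$ formed by the monomials of degree $e$. As $p\nmid e$, the partial derivatives of $g_e$ form a regular sequence. Their contribution to $D_{t,i}$ has norm
\[
|\pi|\,r^{e-1}=p^{3/5-1/(p-1)}(1+o(1)).
\]
The monomials of lower degree contribute at most $1/r$ times this, and all the other terms have norm at most $1+o(1)$. Fix $e$ so large that these terms are strictly smaller. This choice does not depend on $V$.

After scaling, the complex reduces modulo $\varpi$ to $\delta\delta'\dim V$ copies of the Koszul complex of the $\partial_ig_e$ on a polynomial ring. That complex is exact below degree $n$, and its top cohomology has a basis of $(e-1)^n$ monomials. By successive approximation, our complex is also exact below degree $n$. Moreover, the products of these monomials with the chosen bases for $Y$ and $V$ form a basis of its top cohomology, and reduction to this basis has norm at most $1$.

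The same holds, with the same basis, when $\Gamma$ is replaced by $\Delta\Gamma\Delta^{-1}$. The map $v\mapsto v\Delta$ carries this modified complex to the original one, and it is diagonal in our basis. Since $\alpha_t(v)=\psi(v\theta_tA)\Delta$, the matrix of $\alpha_t$ on cohomology is $\mathcal B_t\Delta'$. Here $\Delta'$ consists of $\delta'm$ copies of $\Delta$, and $\|\mathcal B_t\|\le|q|^{-C}$ with $C$ independent of $V$ and $t$.

By (\ref{E: trace}), the Frobenius eigenvalues on $H(\cF_Y)$ at $g\in\W(\F_{q^f})$ are those of a product of $f$ such matrices. Take $j$-th exterior powers. The sum of the $j$ least slopes of $H(\cF_Y)$ is then at least the corresponding sum for $\Delta'$, minus $Cj$. This is the assertion.
\end{proof}

\begin{corollary}\label{C: slopes}
For $s\ge1$ and $k\ge C(s+1)$, the number $N_w(s)$ of slopes of $H_w$ which are at most $s$ satisfies
\[
N_w(s)=\frac{m\dim F_w}{d!\,\lambda_1\cdots\lambda_d}\,s^d+O(s^{d-1/2}),
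\]
uniformly in $k$. For arbitrary $\W\supset\W_0$ we still have $N_w(s)\gg s^d$ for large $s$, uniformly in such $k$.
\end{corollary}

\begin{proof}
By Lemma \ref{L: characters}, the slopes of $V_w$ below $\gamma k-C$ are the sums of a slope of $F_w$ and a number $\sum j_i\lambda_i$ with integers $j_i\ge0$. Counting lattice points in a simplex gives, in this range,
\begin{equation}\label{E: simplex}
h_{V_w}(s)=\frac{\dim F_w}{(d+1)!\,\lambda_1\cdots\lambda_d}\,s^{d+1}+O(s^d+1).
\end{equation}
The slopes of $H_w$ are non-negative, so $N_w(s)\ge h_{H_w}(s)/s$. The last assertion now follows from Lemma \ref{L: phase}.

For the first, write $(\cF_w)_Y=\cF_w\oplus(\cF_w\otimes\mathcal Q)$, where $\mathcal Q$ has finite monodromy and rank $\delta'-1$. Apply Lemma \ref{L: phase} to the two summands and Proposition \ref{P: Hodge} to their sum:
\[
m\,h_{V_w}(s-\tfrac n2)\le h_{H_w}(s)\le\delta'm\,h_{V_w}(s+C)-(\delta'-1)m\,h_{V_w}(s-\tfrac n2).
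\]
So $h_{H_w}(s)$ is $m$ times the right side of (\ref{E: simplex}). Since $h_{H_w}$ is the integral of the nondecreasing function $N_w$,
\[
\frac{h_{H_w}(s)-h_{H_w}(s-\sqrt s)}{\sqrt s}\le N_w(s)\le\frac{h_{H_w}(s+\sqrt s)-h_{H_w}(s)}{\sqrt s},
\]
and the result follows.
\end{proof}

\section{Variation of the weight}

Proposition \ref{P: integral} shows in particular that the nonzero $\gr_\lambda H_w$ with $\lambda\le s$ are irreducible and pairwise non-isomorphic. Therefore
\begin{equation}\label{E: N}
N^\pm(k,s)=\sum_{(-1)^{\ell(w)}=\pm1}N_w(s)\qquad\text{for integers }k\ge C(s+1).
\end{equation}
With Corollary \ref{C: slopes} and (\ref{E: Kostant}), this proves the assertions of Theorems \ref{T: monodromy} and \ref{T: count} about slopes at most $s$ at these integers. It remains to move the weight.

\bigskip\noindent{\bf General weights.} Fix $s\in\Q$, and cover $\Z_p$ by finitely many discs $\Omega$ as in Proposition \ref{P: families}. Over a finite extension of the fraction field of $\cO_\Omega$ we may write, for $\lambda\le s$,
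\begin{equation}\label{E: generic}
[E^+_\lambda]-[E^-_\lambda]=\sum_jn_{\lambda,j}[E_{\lambda,j}],
\end{equation}
where the $n_{\lambda,j}$ are nonzero integers and, for each $\lambda$, the $E_{\lambda,j}$ are absolutely irreducible and pairwise non-isomorphic. The integral closure $\cO'$ of $\cO_\Omega$ in this extension is a Dedekind ring, finite over $\cO_\Omega$. Each $E_{\lambda,j}$ has a stable $\cO'$-lattice, being a subquotient of $E_\lambda^\pm$. Comparing traces, we see that (\ref{E: generic}) specializes at every closed point of $\cO'$. At all but finitely many points the specializations remain absolutely irreducible, by Burnside's theorem, and remain pairwise non-isomorphic, since their traces differ.

The disc $\Omega$ contains arbitrarily large integers. Choose one, $k\geq C(s+1)$, which lies under none of the excluded points, and choose a point above it. By Proposition \ref{P: integral}, the specializations there of the $E_{\lambda,j}$ are exactly the nonzero $\gr_\lambda H_w$. Thus $n_{\lambda,j}=\pm1$. Furthermore $N^\pm(\kappa,s)\le N^\pm(k,s)$ for all $\kappa\in\Omega\cap\Z_p$, with equality outside a finite set.

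At the chosen point, the geometric image is Zariski dense in $\prod\GL(E_{\lambda,j})$. Remove finitely many other points so that the lattices become free. For each $D$, consider the condition that no nonzero polynomial of degree at most $D$ in the matrix entries vanishes on the geometric image. It holds at the chosen point. So there are finitely many group elements at which the values of the monomials of degree at most $D$ form a matrix with determinant nonzero at that point. This determinant vanishes at only finitely many points. Hence the image is Zariski dense outside a countable set of weights.

Let $\Sigma$ be the union of all the excluded weights, as $s$ runs through $\Q$. It is countable. For $\kappa\notin\Sigma$ we have proved parts (1) and (2) of Theorem \ref{T: monodromy}. Part (3) and Theorem \ref{T: count} follow from (\ref{E: N}), because the estimates of Corollary \ref{C: slopes} are uniform in $k$. \qed

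\bigskip\noindent{\bf Closed fibers.} We end with the proof of Corollary \ref{C: fibers}. Let $\mathbf G$ be the product of general linear groups in Theorem \ref{T: monodromy}. Let $\Pi\supset\Pi^0$ be the images in $\mathbf G$ of the arithmetic and geometric fundamental groups of $U$. They are compact $p$-adic Lie groups. If $u_1,u_2,\ldots$ are all the eigenvalues of an element of $\mathbf G$, put
\[
\varphi:=\prod_{0<\max|c_j|\le J}\Big(\prod_ju_j^{c_j}-1\Big).
\]
This is a nonzero regular class function on $\mathbf G$. Since $\mathbf G$ is connected, every open subgroup of $\Pi^0$ is Zariski dense. So $\varphi$ vanishes identically on no open subset of a coset of $\Pi^0$, and its zero set has Haar measure zero in each coset.

By compactness, for every $\epsilon>0$ this zero set lies in an open and closed, conjugation invariant subset of $\Pi$ which has measure less than $\epsilon$ in every coset. By Chebotarev's theorem, $\varphi(\Frob_g)\ne0$ for a proportion tending to $1$ of the $g\in\W(\F_{q^f})$. For such $g$ the $u_j$ are distinct. Thus the determinants in Theorem \ref{T: variation} have no repeated or common factors, and the $u_j$ are the units $\beta_j/q^{\ord\beta_j}$. This proves the corollary. \qed

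\end{document}
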